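\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\triple}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1
    \right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}
\newcommand{\sphere}{\mathbf{S}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\vr}{\varepsilon}
\newcommand{\fbl}{\mathrm{FBL}}
\newcommand{\fvl}{\mathrm{FVL}}
\newcommand{\fbp}{\mathrm{FBL}^{(p)}}
\newcommand{\free}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator*{\Ave}{Ave}

\title[Positive approximation in Banach lattices]{Positive approximation in free Banach lattices, and its failure in general}
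\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Approximation Property does not imply the Positive Approximation Property. For each $p\in(1,\infty)$ we construct a superreflexive Banach lattice, $p$-convex and $q$-concave for every $q>p$, which has the Metric Approximation Property and carries a positive nuclear operator of trace $-1$. For $p=2$, a counterexample can be chosen which, as a Banach space, has an unconditional basis. In contrast, for free $p$-convex lattices and free lattices with an upper $p$-estimate the two properties coincide, in both their bounded and unbounded forms, and are inherited from the underlying Banach space with no loss in the constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and preliminaries}\label{intro}

A Banach space $E$ has the \emph{Approximation Property} (\emph{AP}) if some net of finite rank operators converges to $I_E$ uniformly on compact sets. If the operators can be chosen of norm at most $\lambda$, we speak of the \emph{$\lambda$-AP}; the $1$-AP is also called the \emph{Metric Approximation Property}. On a Banach lattice one can ask that the operators be positive. This defines the \emph{Positive Approximation Property} (\emph{PAP}) and the \emph{$\lambda$-PAP}.

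Szankowski \cite{Sza} constructed a Banach lattice without the AP. Whether a lattice which has the AP must have the PAP is a long-standing question; see \cite{Nie}, \cite{Cas}, \cite{Bla} for background. Its bounded form asks whether the $\lambda$-AP implies the $\nu$-PAP for some $\nu$. Oikhberg \cite{Oik} records this form as open, and obtains positive results for free lattices. Write $\fbp[E]$ for the free $p$-convex Banach lattice over $E$ (with $\fbl[E]=\fbl^{(1)}[E]$), and $\fbl^{\uparrow p}[E]$ for the free lattice with an upper $p$-estimate. By \cite[Theorems 3.4 and 3.5]{Oik}, if $E$ has the $\lambda$-AP, then $\fbp[E]$ has the $\lambda$-PAP, and $\fbl^{\uparrow p}[E]$ has the $K_p\lambda$-PAP; here $K_p$ comes from Pisier's factorization through $L_{p\infty}$. Also, the $\lambda$-AP and the $\lambda$-PAP are equivalent for $\fbp[E]$ \cite[Corollary 3.7]{Oik}.

We first sharpen these results, by removing $K_p$, treating the unbounded properties, and weakening the hypothesis on $E$ to one which is also necessary.

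\begin{thm}\label{t:free}
Let $E$ be a Banach space, and let $\free[E]$ be either $\fbp[E]$ $(1\le p\le\infty)$ or $\fbl^{\uparrow p}[E]$ $(1<p<\infty)$. For $\lambda\ge1$, the following are equivalent:
\begin{enumerate}
\item $\free[E]$ has the PAP (resp.\ the $\lambda$-PAP).
\item $\free[E]$ has the AP (resp.\ the $\lambda$-AP).
\item The canonical embedding $\phi:E\to\free[E]$ is a limit, uniformly on compact sets, of finite rank operators (resp.\ of finite rank operators of norm at most $\lambda$).
\end{enumerate}
In particular, these conditions hold if $E$ has the AP (resp.\ the $\lambda$-AP).
\end{thm}

Our main result is that for general lattices both forms of the question have a negative answer.

\begin{thm}\label{t:main}
For every $p\in(1,\infty)$ there exists a separable superreflexive Banach lattice $X$ such that:
\begin{enumerate}
\item $X$ is $p$-convex, and $q$-concave for every $q>p$.
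\item $X$ has the Metric Approximation Property.
\item $X$ fails the PAP. In fact, $I_X$ is not a limit of positive compact operators uniformly on compact sets, and there is a positive nuclear operator on $X$ with trace $-1$.
\end{enumerate}
\end{thm}

One cannot reach $q=p$ in (1): a lattice which is $p$-convex and $p$-concave is lattice isomorphic to an $L_p$-space \cite[Sections 1.b and 1.d]{LT2}, and so has the PAP. For $p=2$ we can strengthen (2) considerably.

\begin{thm}\label{t:basis}
There exists a Banach lattice, $2$-convex and $q$-concave for every $q>2$, which fails the PAP, although as a Banach space it has an unconditional basis.
\end{thm}

Theorem \ref{t:free} is proved in Section \ref{s:free}. Its model is the theorem of Godefroy and Kalton \cite{GK} on the $\lambda$-AP of Lipschitz-free spaces. Jung \cite{Jung} has recently proved the unbounded version of that theorem, and Lemma \ref{l:continuity} is the lattice counterpart of his Lemma 3.2.

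Sections \ref{s:finite} and \ref{s:example} contain the proof of Theorem \ref{t:main}. Two of its ingredients are borrowed: the comparison of consecutive ``partial traces'', due to Enflo \cite{Enf}, and the use of $\ell_r(L_p)$-norms attached to nearly independent partitions, due to Szankowski \cite{Sza} (see also \cite[Section 1.g]{LT2}). The new ingredient is Proposition \ref{p:block}. It provides a family of rectangles which covers the complement of the diagonal, together with a signed averaging operator whose kernel cancels on each rectangle. Our norm forces every bounded operator to have small total pairing with these rectangles. A positive operator cannot achieve this by cancellation, and so it has to stay near the diagonal. Theorem \ref{t:basis} is proved in Section \ref{s:basis}, where we also answer a question from \cite{Oik} on positive factorization through free lattices.

All spaces are real. We use \cite{LT1} and \cite{LT2} for standard facts, and write $p'=p/(p-1)$. The unit ball and the unit sphere of $E$ are $\ball(E)$ and $\sphere(E)$. Finite sets, and products of finite sets, carry the uniform probability measure, always denoted by $\mu$. We write $\|\cdot\|_p$ for the norm of $L_p(\mu)$, and $\langle f,g\rangle=\int fg\,d\mu$.

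\section{Positive approximation in free lattices}\label{s:free}

In this section $\mathcal C$ is either the class of $p$-convex Banach lattices, or that of Banach lattices with an upper $p$-estimate (with constant $1$ in both cases), and $\free[E]\in\mathcal C$ is the corresponding free lattice \cite{JLTTT}. Thus, each operator $u:E\to Z$ with $Z\in\mathcal C$ determines a unique lattice homomorphism $\widehat u:\free[E]\to Z$ with $\widehat u\phi=u$, and $\|\widehat u\|=\|u\|$. An operator $T:E\to G$ between Banach spaces induces $\overline T:\free[E]\to\free[G]$, of the same norm. The sublattice $\fvl[E]$ generated by $\phi(E)$ is dense. It can be viewed as a lattice of functions on $E^*$, and then $\overline Tf=f\circ T^*$. If $\dim G<\infty$, then $\free[G]$ consists of all continuous positively homogeneous functions on $G^*$, and its norm is equivalent to the norm $\|\cdot\|_\infty$ of $C(\sphere(G^*))$ \cite[Remark 3.1]{Oik}.

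\begin{lem}\label{l:fin dim}
If $\dim G<\infty$, then $\free[G]$ has the $1$-PAP.
\end{lem}

\begin{proof}
Let $dT$ be a left Haar measure on $GL(G)$. For $\vr\in(0,1)$, pick a continuous probability density $\rho$ with compact support in $\{T:\|T-I\|<\vr\}$, and set
$$U_\vr f=\int\overline Tf\,\rho(T)\,dT .$$
Then $U_\vr\ge0$ and $\|U_\vr\|\le1+\vr$. By uniform continuity, $U_\vr f\to f$ as $\vr\to0$.

We claim that $U_\vr$ is compact. Given $x^*,y^*\in\sphere(G^*)$, choose $e\in\sphere(G)$ with $x^*(e)=1$, and let $S=I+(y^*-x^*)\otimes e$. Then $S^*x^*=y^*$, and $\|S-I\|=\|x^*-y^*\|$. If this number is less than $1$, the invariance of $dT$ gives
$$|U_\vr f(y^*)-U_\vr f(x^*)|\le\|f\|_\infty\int\|T\|\,|\rho(S^{-1}T)-\rho(T)|\,dT .$$
The integral tends to $0$ as $S\to I$, so the claim follows from the Arzel\`a--Ascoli Theorem.

Partitions of unity yield a bounded net of positive finite rank operators $P_\alpha$ on $C(\sphere(G^*))$, converging pointwise to the identity. By compactness, $\|P_\alpha U_\vr-U_\vr\|\to0$. Hence $(1+2\vr)^{-1}P_\alpha U_\vr$ is eventually a positive finite rank contraction on $\free[G]$, and such operators approximate the identity.
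\end{proof}

\begin{lem}\label{l:continuity}
If a net of operators $u_\alpha:E\to\free[E]$ (not necessarily bounded in norm) converges to $\phi$ uniformly on compact sets, then $\widehat{u_\alpha}\to I$ uniformly on compact sets.
\end{lem}

\begin{proof}
We begin with a localization (compare \cite[Section 5]{Oik}). Let $f\in\fvl[E]$ be a lattice expression in $\phi(e_1),\ldots,\phi(e_N)$. For a finite dimensional $G\subset E$ containing these vectors, let $f_G$ be the same expression, evaluated in $\free[G]$. Take an ultrafilter $\mathcal U$ on the set of finite dimensional subspaces of $E$, refining the order filter. The ultraproduct $\prod_{\mathcal U}\free[G]$ belongs to $\mathcal C$, and the canonical embeddings $G\to\free[G]$ induce an isometry $J$ of $E$ into it. Since $\widehat Jf=(f_G)_{\mathcal U}$, we have $\lim_{\mathcal U}\|f_G\|\le\|f\|$.

A compact subset of $\free[E]$ lies in the closed convex hull of a null sequence $(f_n)$, which can be taken from the dense subspace $\fvl[E]$ (see the proof of \cite[Proposition 1.e.2]{LT1}). Choose $t_n>\|f_n\|$ with $t_n\to0$, and finite dimensional $G_n$ with $\|(f_n)_{G_n}\|<t_n$. The set $\bigcup_n\sqrt{t_n}\,\ball(G_n)$ is compact. Hence, for all large $\alpha$, we have $\|u_\alpha|_{G_n}\|\le1+t_n^{-1/2}$ for every $n$. As $\widehat{u_\alpha}f_n=\widehat{u_\alpha|_{G_n}}(f_n)_{G_n}$, for these $\alpha$ we get
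$$\|\widehat{u_\alpha}f_n-f_n\|\le2t_n+\sqrt{t_n}\quad\text{for all } n.$$
For each fixed $n$, the continuity of lattice operations gives $\widehat{u_\alpha}f_n\to f_n$. Therefore $\sup_n\|\widehat{u_\alpha}f_n-f_n\|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:free}]
The implications (1) $\Rightarrow$ (2) $\Rightarrow$ (3) are clear, as is the fact that (3) follows from the corresponding property of $E$. Assume (3). A finite rank operator $u:E\to\free[E]$ factors as $vq$, where $q:E\to G=E/\ker u$ is the quotient map and $\|v\|=\|u\|$. Then $\widehat u=\widehat v\,\overline q$ factors through $\free[G]$. By Lemma \ref{l:fin dim}, $\widehat u$ is a limit, uniformly on compact sets, of positive finite rank operators of norm at most $\|u\|$. Now (1) follows from Lemma \ref{l:continuity}.
\end{proof}

\section{A finite dimensional construction}\label{s:finite}

From now on $p\in(1,\infty)$ is fixed. The counterexample will be assembled from the following blocks.

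\begin{prop}\label{p:block}
There exists $k_*=k_*(p)$ with the following property. Let $k\ge k_*$ be an integer, and let $\FF$ be a field with $2^s$ elements, where $1\le s\le k^4$. Then there are a finite set $Y$, a uniformly distributed map $\sigma:Y\to\FF^2$, an operator $\tau$ on $L_p(Y)$, a number $\Lambda\le2^{3k}$, and a family $(F_a,G_a,w_a)_{a\in\cA}$ with $|\cA|\le2^{5k}$, such that:
\begin{enumerate}
\item $\|\tau\|\le2$ and $\tau\one=\one$. For every $f$, $\int\tau f=\int f$, and the random variables $\tau f$ and $\sigma$ are independent.
\item $F_a$ and $G_a$ are disjoint subsets of $Y$, and $\mu(F_a)\ge2^{-3k}$. Whenever $z',z\in Y$ are distinct, $(z',z)\in F_a\times G_a$ for some $a$.
\item The function $w_a:Y\to[1,\Lambda]$ equals $1$ on $F_a$ and $\Lambda$ on $G_a$, and $\|w_a\tau f\|_p\le6\|w_af\|_p$ for every $f$.
\item $\Lambda^{-1}\sum_{a\in\cA}\mu(F_a)^{1/p}\mu(G_a)^{1/p'}\le1/k$.
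\end{enumerate}
\end{prop}

We first describe the source of cancellation. Let
$$\kappa=1/\max\{p,p'\},\qquad\theta=2^{-2k-2}.$$
On $D_0=\ZZ_2^k\times\ZZ_2$ consider the kernel
$$h\big((v,\alpha),(u,\beta)\big)=(-1)^{v\cdot u+\alpha+\beta}.$$
It has mean zero in each variable. The associated integral operator $H$ has norm $2^{-k/2}$ on $L_2(D_0)$, by the orthogonality of the Walsh functions, and is contractive on $L_1$ and $L_\infty$. By the Riesz--Thorin Theorem, its norm on $L_p(D_0)$ is at most $2^{-\kappa k}$.

Let $D=D_0^3\times\FF^2$. For $v,u\in D$ and $i\in\{1,2,3\}$ write $h_i=h(v_i,u_i)$, and define
$$t(v,u)=1-h_1h_2-h_1h_3-h_2h_3 .$$
This kernel does not depend on the $\FF^2$-components of $v$ and $u$. It takes only the values $\pm2$, and has mean $1$ in each variable.

\begin{lem}\label{l:rectangles}
The set $D\times D$ can be covered by at most $3\theta^{-2}$ rectangles $B\times A$, with $\mu(A)=\mu(B)=\theta$, for each of which the operator with kernel $\one_B(v)t(v,u)\one_A(u)$ has norm at most $2\theta\,2^{-\kappa k}$ on $L_p(D)$.
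\end{lem}

\begin{proof}
Let $\{i,j,l\}=\{1,2,3\}$ with $j<l$, and let $a,a',b,b'\in D_0$ satisfy $h(b,a)=h(b',a')=:\epsilon$. Put
$$A=\{u:u_j=a,\ u_l=a'\},\qquad B=\{v:v_j=b,\ v_l=b'\}.$$
There are at most $3|D_0|^4=3\theta^{-2}$ such rectangles. They cover $D\times D$, because two of the three signs $h_1,h_2,h_3$ always agree. On $B\times A$ we have $t=-2\epsilon h_i$. If $A$ and $B$ are identified with $D_0\times\FF^2$, our operator becomes $-2\epsilon\theta$ times the tensor product of $H$ with averaging over $\FF^2$. The estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:block}]
Let $L=2k+2+\lfloor\kappa k\rfloor$ and $\Lambda=2^L=\theta^{-1}2^{\lfloor\kappa k\rfloor}$. For $k\ge4$ we have $L\le3k$. Set
$$Y=\ZZ_L\times D^{\ZZ_L},$$
and call $\{j\}\times D^{\ZZ_L}$ the \emph{$j$-th layer}. Let $\sigma(j,y)$ be the $\FF^2$-component of $y_j$. Denote by $y^{j,u}$ the result of replacing the $j$-th coordinate of $y$ by $u$, and define
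$$(\tau f)(j,y)=\int_Dt(y_j,u)\,f(j-1,y^{j,u})\,d\mu(u).$$
Let $K$ be given by the same formula, with $t$ replaced by $1$. Then $K$ is a contraction on $L_p(Y)$, and $|\tau f|\le2K|f|$. As $t$ has mean $1$ in each variable, $\tau\one=\one$ and $\int\tau f=\int f$. Also, $(\tau f)(j,y)$ does not change when the $\FF^2$-component of $y_j$ is changed. This proves (1).

Encode the elements of $D^{\ZZ_L}$ by strings of $d=L(3k+3+2s)$ binary digits. For each $j\in\ZZ_L$, we use pairs $(F,G)$ of two kinds.
\begin{itemize}
\item[(I)] For each rectangle $B\times A$ from Lemma \ref{l:rectangles},
$$F=\{(j,y):y_{j+1}\in A\},\qquad G=\{(i,y):i\ne j,\ y_{j+1}\in B\}.$$
\item[(II)] For each of the $d$ digits and each $e\in\{0,1\}$, $F$ is the part of the $j$-th layer where this digit equals $e$, and $G$ is the rest of that layer.
\end{itemize}
Pairs of points from different layers are covered by (I), and pairs of distinct points from the same layer by (II). There are at most $3L\theta^{-2}$ pairs of kind (I), for which $\mu(F)=\theta/L$ and $\mu(G)\le\theta$. There are $2Ld$ pairs of kind (II), for which $\mu(F)=\mu(G)=1/(2L)$. Thus the sum in (4), including the factor $\Lambda^{-1}$, is at most
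$$\Lambda^{-1}(3L\theta^{-1}+d)\le(3L+d)\,2^{-\lfloor\kappa k\rfloor}.$$
Since $L$ and $d$ are bounded by polynomials in $k$, we obtain (2), (4), and $|\cA|\le2^{5k}$, provided $k$ is large.

It remains to prove (3). Fix a pair $(F,G)$ associated with $j$. Set $w=\Lambda$ on $G$, and on the complement of $F$ in the $j$-th layer. At all remaining points of the layer $j+i$ ($0\le i<L$), set $w=2^i$. In particular, $w=1$ on $F$, and $2^i\le w\le\Lambda$ on the whole layer $j+i$.

Call $(z',z)$ an \emph{edge} if $z=(m,y)$ and $z'=(m-1,y^{m,u})$ for some $m,y,u$. The kernel of $\tau$ is supported on edges. We claim that
\begin{equation}\label{eq:edges}
w(z)\le2w(z')\quad\text{for every edge }(z',z)\notin F\times G .
\end{equation}
Suppose $z$ lies in the layer $j+i$, where now $1\le i\le L$. Then $w(z')\ge2^{i-1}$. If $i=L$ or $z\notin G$, then $w(z)\le2^i$, and we are done. Otherwise $i<L$ and $z\in G$, so the pair is of kind (I). If $i=1$, then $z'$ lies in the $j$-th layer but not in $F$, hence $w(z')=\Lambda$. If $1<i<L$, then $z'$ is outside the $j$-th layer, and has the same $(j+1)$-st coordinate as $z$. Hence $z'\in G$, and again $w(z')=\Lambda$. This proves \eqref{eq:edges}.

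Write $\tau=\tau'+\tau''$, where $\tau''f=\one_G\,\tau(\one_Ff)$. By \eqref{eq:edges}, $|w\tau'f|\le4K(w|f|)$, so $\|w\tau'f\|_p\le4\|wf\|_p$. For kind (II), $\tau''=0$. For kind (I), $\tau''$ maps the $j$-th layer to the next one, acting on the coordinate $j+1$ as the operator from Lemma \ref{l:rectangles}. Therefore
$$\|w\tau''f\|_p\le\Lambda\cdot2\theta\,2^{-\kappa k}\|\one_Ff\|_p\le2\|wf\|_p ,$$
and (3) follows.
\end{proof}

\section{A lattice without the Positive Approximation Property}\label{s:example}

\subsection{Definition of the lattice}\label{ss:norm}

Fix an integer $\nu\ge4$ with $\nu!\ge\max\{k_*,26p\}$. For $n\ge0$ define
$$k_n=(n+\nu)!,\qquad Q_n=2^{k_n^2},\qquad\frac1{r_n}=\frac1p-\frac1{p(n+\nu)},\qquad R_n=Q_n^{1/p-1/r_n},$$
and $c_n=2^{-9k_n}R_n$. Note that $r_n$ decreases to $p$. For $n\ge1$ we have $\log_2R_n=k_nk_{n-1}/p\ge26k_n$, and $R_{n-1}\le R_n^{1/2}$. Hence $nR_{n-1}\le2^{k_n}R_n^{1/2}\le2^{-12k_n}R_n$, which gives
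\begin{equation}\label{eq:growth}
R_n\ge2^{12k_n}\Big(1+\sum_{1\le m<n}R_m\Big),\qquad c_n\ge2^{3k_n}\Big(1+\sum_{1\le m<n}R_m\Big).
\end{equation}

Let $\FF_n$ be the field with $Q_n$ elements. Since $k_{n+1}^2\le k_n^4$, we can apply Proposition \ref{p:block} with $k=k_n$ and $\FF=\FF_{n+1}$. Denote the resulting objects by $Y_n$, $\sigma_n$, $\tau_n$, $\Lambda_n$, and $(F_a,G_a,w_a)_{a\in\cA_n}$. Let
$$\Omega=\prod_{n\ge0}Y_n .$$
For $a\in\cA_n$, we view $F_a$, $G_a$, $w_a$ as living on $\Omega$, through the coordinate $x_n$. Denote by $X_n$ the space of functions of $x_0,\ldots,x_n$, by $\cP_n$ the corresponding finite partition of $\Omega$, and by $\EE_n$ the conditional expectation onto $X_n$.

For $n\ge1$, the random variable $\xi_n(x)=\sigma_{n-1}(x_{n-1})$ is uniformly distributed in the plane $\FF_n^2$. As $|\cA_n|\le2^{5k_n}\le Q_n$, we can choose distinct slopes $\gamma_a\in\FF_n$ ($a\in\cA_n$). For $b\in\FF_n$, let $S_{ab}\subset\Omega$ be the set where $\xi_n$ lies on the line $\{(z,\gamma_az+b):z\in\FF_n\}$. These sets depend on $x_{n-1}$ only. For each $a$ they form a partition of $\Omega$, and
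\begin{equation}\label{eq:lines}
\mu(S_{ab})=Q_n^{-1},\qquad\mu(S_{ab}\cap S_{a'b'})=Q_n^{-2}\quad(a\ne a').
\end{equation}
For $f\in L_p(\Omega)$ and $n\ge1$ set
$$\triple{f}_n=c_n\Big(\sum_{a\in\cA_n}\sum_{b\in\FF_n}\|\one_{S_{ab}}w_af\|_p^{r_n}\Big)^{1/r_n},\qquad
\|f\|=\Big(\|f\|_p^p+\sum_{n\ge1}\triple{f}_n^p\Big)^{1/p}.$$
We shall use the following bound for the $\ell_{r_n}$-norm of a vector of ones, indexed by the pairs $(a,b)$:
\begin{equation}\label{eq:count}
(|\cA_n|Q_n)^{1/r_n}\le2^{5k_n}R_n^{-1}Q_n^{1/p}.
\end{equation}

\begin{lem}\label{l:basic}
For every $f\in L_p(\Omega)$, $\triple{f}_n\le R_n\|f\|_p$. If $f$ is independent of $\xi_n$, then $\triple{f}_n\le2^{-n}\|f\|_p$.
\end{lem}

\begin{proof}
Since $r_n>p$, for each $a$ we have
$$\Big(\sum_b\|\one_{S_{ab}}w_af\|_p^{r_n}\Big)^{1/r_n}\le\|w_af\|_p\le2^{3k_n}\|f\|_p .$$
Summing over $a$ gives $\triple{f}_n\le2^{8k_n}c_n\|f\|_p\le R_n\|f\|_p$. If $f$ is independent of $\xi_n$, then $\|\one_{S_{ab}}w_af\|_p\le2^{3k_n}Q_n^{-1/p}\|f\|_p$. By \eqref{eq:count},
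$$\triple{f}_n\le2^{8k_n}c_nR_n^{-1}\|f\|_p=2^{-k_n}\|f\|_p\le2^{-n}\|f\|_p .\qedhere$$
\end{proof}

The functions with $\|f\|<\infty$ form a Banach lattice. It contains each $X_m$, because the elements of $X_m$ are independent of $\xi_n$ for $n\ge m+2$. We define $X$ to be the closure of $\bigcup_mX_m$ in this lattice.

By construction, $X$ is lattice isometric to a sublattice of
\begin{equation}\label{eq:ambient}
\Big(L_p(\Omega)\oplus\bigoplus_{n\ge1}\ell_{r_n}^{|\cA_n|Q_n}(L_p(\Omega))\Big)_p .
\end{equation}
All summands are $p$-convex with constant $1$. If $q>p$, then all but finitely many of them are $q$-concave with constant $1$, and the others are lattice isomorphic to $L_p$-spaces. Hence $X$ is $p$-convex, and $q$-concave for every $q>p$. In particular, it is superreflexive \cite[Theorem 1.f.1]{LT2}.

\subsection{Approximation by signed operators}\label{ss:AP}

For $n\ge1$, let $T_nf$ be obtained by applying $\tau_n$ to $\EE_nf$ in the variable $x_n$. The range of $T_n$ lies in $X_n$. The operator $T_n$ commutes with multiplication by elements of $X_{n-1}$, and fixes these elements.

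\begin{lem}\label{l:Tn}
For $f\in L_p(\Omega)$ we have $\|T_nf\|_p\le2\|f\|_p$, and
$$\triple{T_nf}_m\le6\triple{f}_m\quad(m\le n),\qquad\triple{T_nf}_m\le2^{1-m}\|f\|_p\quad(m>n).$$
\end{lem}

\begin{proof}
The first estimate follows from $\|\tau_n\|\le2$ and Fubini's Theorem. Let $a\in\cA_m$ and $b\in\FF_m$. If $m<n$, then $\one_{S_{ab}}w_a\in X_{n-1}$, so
$$\|\one_{S_{ab}}w_aT_nf\|_p=\|T_n(\one_{S_{ab}}w_af)\|_p\le2\|\one_{S_{ab}}w_af\|_p .$$
If $m=n$, then $\one_{S_{ab}}\in X_{n-1}$ and $w_a\in X_n$. Applying Proposition \ref{p:block}(3) for each fixed $(x_0,\ldots,x_{n-1})$, we get
$$\|\one_{S_{ab}}w_aT_nf\|_p\le6\|\one_{S_{ab}}w_a\EE_nf\|_p\le6\|\one_{S_{ab}}w_af\|_p .$$
Finally, if $m>n$, then $T_nf$ is independent of $\xi_m$. For $m\ge n+2$ this holds because $T_nf\in X_n$. For $m=n+1$ it follows from Proposition \ref{p:block}(1), applied for each fixed $(x_0,\ldots,x_{n-1})$. Lemma \ref{l:basic} completes the proof.
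\end{proof}

Thus the finite rank operators $T_n$ have norm at most $6$ on $X$, and converge pointwise to $I_X$. So $X$ has the AP. By Grothendieck's theorem, a separable dual space with the AP has the Metric Approximation Property \cite[Theorem 1.e.15]{LT1}. This establishes parts (1) and (2) of Theorem \ref{t:main}.

\subsection{The obstruction for positive operators}\label{ss:PAP}

For $n\ge1$, $a\in\cA_n$ and $b\in\FF_n$, put
$$f_{ab}=\one_{S_{ab}\cap F_a},\qquad g_{ab}=\one_{S_{ab}\cap G_a}.$$
Bounded functions are regarded as functionals on $X$ by integration.

\begin{lem}\label{l:nuclear}
For every $n\ge1$,
$\displaystyle\sum_{a\in\cA_n}\sum_{b\in\FF_n}\|f_{ab}\|\,\|g_{ab}\|_{X^*}\le\frac4{k_n}$.
\end{lem}

\begin{proof}
Fix $a$ and $b$. The set $S_{ab}$ is independent of $F_a$ and of $G_a$. Let
$$\eta=\|f_{ab}\|_p=\mu(F_a)^{1/p}Q_n^{-1/p},$$
so that $Q_n^{-1/p}\le2^{3k_n}\eta$. We estimate $\triple{f_{ab}}_m$ in three ranges of $m$. By Lemma \ref{l:basic} and \eqref{eq:growth},
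$$\|f_{ab}\|_p+\sum_{1\le m<n}\triple{f_{ab}}_m\le\Big(1+\sum_{1\le m<n}R_m\Big)\eta\le c_n\eta .$$
For $m>n$, the function $\one_{S_{ab}}$ dominates $f_{ab}$, and is independent of $\xi_m$. Hence
$$\sum_{m>n}\triple{f_{ab}}_m\le\sum_{m>n}2^{-m}Q_n^{-1/p}\le2^{3k_n}\eta\le c_n\eta .$$
For $m=n$, consider the numbers $\|\one_{S_{a'b'}}w_{a'}f_{ab}\|_p$. The one with $(a',b')=(a,b)$ equals $\eta$, because $w_a=1$ on $F_a$. By \eqref{eq:lines}, each of the others is at most $2^{3k_n}Q_n^{-2/p}$. Therefore, by \eqref{eq:count} and \eqref{eq:growth},
$$\triple{f_{ab}}_n\le c_n\big(\eta+2^{8k_n}R_n^{-1}Q_n^{-1/p}\big)\le c_n\eta\big(1+2^{11k_n}R_n^{-1}\big)\le2c_n\eta .$$
Altogether, $\|f_{ab}\|\le4c_n\mu(F_a)^{1/p}Q_n^{-1/p}$.

On the other hand, $w_a=\Lambda_n$ on $G_a$. So, for every $f\in X$, H\"older's Inequality gives
$$|\langle f,g_{ab}\rangle|\le\|g_{ab}\|_{p'}\,\Lambda_n^{-1}\|\one_{S_{ab}}w_af\|_p\le\mu(G_a)^{1/p'}Q_n^{-1/p'}\Lambda_n^{-1}c_n^{-1}\|f\| .$$
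Consequently,
$$\|f_{ab}\|\,\|g_{ab}\|_{X^*}\le4Q_n^{-1}\Lambda_n^{-1}\mu(F_a)^{1/p}\mu(G_a)^{1/p'}.$$
Now sum over the $Q_n$ values of $b$, and apply Proposition \ref{p:block}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(3)]
For an operator $U$ on $X$ and $n\ge0$, define
$$\beta_n(U)=\sum_{P\in\cP_n}\langle U\one_P,\one_P\rangle=\Ave_\epsilon\,\langle U\epsilon,\epsilon\rangle ,$$
where $\epsilon$ runs over the $\pm1$-valued functions in $X_n$. Clearly $\beta_n(I_X)=1$ and $|\beta_n(U)|\le\|U\|\,\|\one\|$. For a rank one operator $U=x^*\otimes x$,
$$|\beta_n(U)|\le\sum_{P\in\cP_n}|x^*(\one_P)|\int_P|x|\le\|x^*\|\,\|\one\|\max_{P\in\cP_n}\int_P|x|\longrightarrow0 .$$
Since $X$ has the AP, compact operators on $X$ are norm limits of finite rank ones. Hence $\beta_n(U)\to0$ for every compact $U$.

For $n\ge1$, let
$$\Gamma_n(U)=\sum_{a\in\cA_n}\sum_{b\in\FF_n}\Ave_\epsilon\,\langle U(\epsilon f_{ab}),\epsilon g_{ab}\rangle ,$$
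where $\epsilon$ now runs over the $\pm1$-valued functions in $X_{n-1}$. For each $a$, the sets $S_{ab}$ partition $\Omega$ and are unions of elements of $\cP_{n-1}$. Therefore
\begin{equation}\label{eq:Gamma}
\Gamma_n(U)=\sum_{P\in\cP_{n-1}}\sum_{a\in\cA_n}\langle U\one_{P\cap F_a},\one_{P\cap G_a}\rangle .
\end{equation}
In particular, $\Gamma_n(I_X)=0$. On the other hand,
\begin{equation}\label{eq:beta}
\beta_{n-1}(U)-\beta_n(U)=\sum_{P\in\cP_{n-1}}\ \sum_{\substack{z',z\in Y_n\\ z'\ne z}}\langle U\one_{P\cap\{x_n=z'\}},\one_{P\cap\{x_n=z\}}\rangle .
\end{equation}
Suppose $U\ge0$. Then all the pairings above are non-negative. By Proposition \ref{p:block}(2), each term of \eqref{eq:beta} occurs at least once in the expansion of \eqref{eq:Gamma}. Thus
\begin{equation}\label{eq:key}
\beta_{n-1}(U)-\beta_n(U)\le\Gamma_n(U)\qquad(U\ge0).
\end{equation}

Consider the functional $\Phi=\sum_{n\ge1}\Gamma_n-\beta_0$. By Lemma \ref{l:nuclear}, and since $\sum_n1/k_n<\infty$, it can be written as
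$$\Phi(U)=\sum_iz_i^*(Uz_i),\qquad\text{with }\ \sum_i\|z_i\|\,\|z_i^*\|<\infty .$$
So $\Phi$ is continuous for the topology of uniform convergence on compact sets \cite[Proposition 1.e.3]{LT1}. Summing \eqref{eq:key} over $n$, we see that $\Phi(U)\ge0$ for every positive compact $U$. However, $\Phi(I_X)=-1$. Hence $I_X$ is not in the closure of the positive compact operators.

Finally, let $N=\sum_iz_i^*\otimes z_i$. This nuclear operator has trace $\Phi(I_X)=-1$ (the trace is well defined because $X$ has the AP). For $x\ge0$ and $x^*\ge0$ we have $x^*(Nx)=\Phi(x^*\otimes x)\ge0$, so $N$ is positive.
\end{proof}

\begin{rem}\label{r:regular}
Nor can $I_X$ be approximated by finite rank operators which are bounded in the regular norm. If $U$ has finite rank, then \eqref{eq:beta} and \eqref{eq:key} give $|\beta_{n-1}(U)-\beta_n(U)|\le\Gamma_n(|U|)$. By Lemma \ref{l:nuclear},
$$|\beta_n(U)|\le4\big\||U|\big\|\sum_{m>n}k_m^{-1}.$$
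If finite rank operators $U_\alpha$ converge to $I_X$ pointwise, then $\beta_n(U_\alpha)\to1$ for every $n$, and so $\big\||U_\alpha|\big\|\to\infty$.
\end{rem}

\section{Unconditional bases and positive factorizations}\label{s:basis}

Take $p=2$ in the construction of Section \ref{s:example}. Let $V$ be the completion of the space of finitely supported sequences $(f_n)_{n\ge1}$, with $f_n\in X_n$, under the norm
$$\|(f_n)\|_V=\Big\|\Big(\sum_n|f_n|^2\Big)^{1/2}\Big\| .$$
The sequences having $\one_P$ ($P\in\cP_n$) in the $n$-th place and $0$ elsewhere form a $1$-unconditional basis of $V$. With the coordinatewise order, $V$ is a sublattice of the space \eqref{eq:ambient}, with $L_2(\Omega)$ replaced by $L_2(\Omega;\ell_2)$. Hence it is $2$-convex, and $q$-concave for every $q>2$.

\begin{prop}\label{p:complemented}
For $p=2$, $X$ is isomorphic to a complemented subspace of $V$.
\end{prop}

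\begin{proof}
Let $H_0=X_0$, $H_j=X_j\ominus X_{j-1}\subset L_2(\Omega)$ for $j\ge1$, and $H_{-1}=\{0\}$. By Proposition \ref{p:block}(1), $\EE_{n-1}T_n=\EE_{n-1}$. So, for $n\ge1$, the operator $T_n$ is the identity on $H_j$ for $j<n$, leaves $H_n$ invariant, and vanishes on $H_j$ for $j>n$. Put $T_0=T_{-1}=0$, and for $n\ge1$ let
$$\Delta_n=T_n-T_{n-1},\qquad\Theta_n=T_{n+1}-T_{n-2}.$$
Both operators have norm at most $4$ on $L_2(\Omega)$. The operator $\Delta_n$ takes values in $H_{n-1}\oplus H_n$, and vanishes on its orthogonal complement. The operator $\Theta_n$ takes values in $H_{n-2}\oplus\cdots\oplus H_{n+1}$, and is the identity on $H_{n-1}\oplus H_n$. By orthogonality, for any finite $J\subset\mathbb N$ and any $f,f_n\in L_2(\Omega)$,
\begin{equation}\label{eq:L2}
\Big(\sum_{n\in J}\|\Delta_nf\|_2^2\Big)^{1/2}\le6\|f\|_2,\qquad
\Big\|\sum_{n\in J}\Theta_nf_n\Big\|_2\le8\Big(\sum_{n\in J}\|f_n\|_2^2\Big)^{1/2}.
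\end{equation}
(For the second inequality, split $J$ into residue classes modulo $4$.)

Define $Af=(\Delta_nf)_n$ for $f\in\bigcup_mX_m$, and $B(f_n)=\sum_n\Theta_nf_n$ for finitely supported sequences. Then $BAf=\sum_n\Delta_nf=f$, so it suffices to show that $A:X\to V$ and $B:V\to X$ are bounded.

Fix $m\ge1$, and write $g=(\sum_n|f_n|^2)^{1/2}$. For $n\ge m+3$, the operators $\Delta_n$ and $\Theta_n$ commute with multiplication by $\one_{S_{ab}}w_a\in X_m$ ($a\in\cA_m$, $b\in\FF_m$). Hence \eqref{eq:L2} implies
$$\triple{\Big(\sum_{n\ge m+3}|\Delta_nf|^2\Big)^{1/2}}_m\le6\triple{f}_m,\qquad
\triple{\sum_{n\ge m+3}\Theta_nf_n}_m\le8\triple{g}_m .$$
For the other indices we use Lemma \ref{l:Tn}. Let $C$ stand for $\Delta_n$ or $\Theta_n$, and let $\psi\in L_2(\Omega)$. Then
\begin{align*}
\triple{C\psi}_m&\le2^{2-m}\|\psi\|_2&&(n\le m-2),\\
\triple{C\psi}_m&\le12\triple{\psi}_m+2^{2-m}\|\psi\|_2&&(m-1\le n\le m+2).
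\end{align*}
As $|f_n|\le g$, the triangle inequality yields
\begin{align*}
\triple{\Big(\sum_n|\Delta_nf|^2\Big)^{1/2}}_m&\le54\triple{f}_m+(m+2)2^{2-m}\|f\|_2,\\
\triple{\sum_n\Theta_nf_n}_m&\le56\triple{g}_m+(m+2)2^{2-m}\|g\|_2 .
\end{align*}
Taking $\ell_2$-sums over $m$, and using \eqref{eq:L2} for the term $\|\cdot\|_2$ of the norm, we conclude that $A$ and $B$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basis}]
The lattice $W=X\oplus_2\ell_2(V)$ is $2$-convex, and $q$-concave for every $q>2$. It fails the PAP, since $X$ is a projection band in it. We now use Pe{\l}czy\'nski's decomposition method. By Proposition \ref{p:complemented}, $V\simeq X\oplus V_0$ for some Banach space $V_0$, hence
$$\ell_2(V)\simeq\ell_2(X)\oplus\ell_2(V_0)\simeq X\oplus\ell_2(X)\oplus\ell_2(V_0)\simeq W .$$
The space $\ell_2(V)$ has an unconditional basis, and so does $W$.
\end{proof}

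The basis projections of $\ell_2(V)$ are positive contractions, so this lattice has the $1$-PAP. We therefore obtain:

\begin{cor}
Among Banach lattices, the PAP is not invariant under isomorphisms of the underlying Banach spaces.
\end{cor}

At the end of \cite[Section 3]{Oik} it is asked whether the identity of every Banach lattice $Z$ factors through $\fbl[Z]$ by positive operators. The answer is negative.

\begin{cor}
Let $X$ be any of the lattices from Theorem \ref{t:main}, and let $\free[X]$ be any of the free lattices from Theorem \ref{t:free}. There are no positive operators $u:X\to\free[X]$ and $v:\free[X]\to X$ with $vu=I_X$.
\end{cor}

\begin{proof}
By Theorem \ref{t:free}, $\free[X]$ has the $1$-PAP. Such a factorization would pass the PAP on to $X$.
\end{proof}

\end{document}
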